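\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}

\title{Anomalous Ohmic Dissipation in the Zero-Resistivity Limit of the Viscous Incompressible MHD Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unforced incompressible magnetohydrodynamic (MHD) equations on the three-dimensional torus, and let the resistivity tend to zero while the viscosity and the initial data stay fixed. We prove that the Ohmic dissipation need not tend to zero. There are finite-energy perturbations of a uniform magnetic field, of any strength, such that along a sequence of resistivities all but an arbitrarily small fraction of the perturbation energy becomes Joule heat within a prescribed time. A positive anomaly also occurs for perturbations of arbitrarily small energy. For the same data, two sequences of resistivities lead to two different finite-energy weak solutions of the viscous non-resistive equations. The proof uses a Cantor-like chain of magnetic islands, which carries a force of order one to very small scales, and a resistive merging of islands, which closes the chain.
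\end{abstract}

\section{Introduction}

We study the incompressible MHD equations
\begin{equation}\label{mhd}
\begin{cases}
v_t+v\cdot\nabla v+\nabla p-\nu\Delta v=M\cdot\nabla M,\\
M_t+v\cdot\nabla M-\eta\Delta M=M\cdot\nabla v,\\
\dv v=\dv M=0
\end{cases}
\end{equation}
on $\T^3$, where $\T=\mathbb{R}/\mathbb{Z}$. Here $v$ is the velocity, $M$ the magnetic field and $p$ the total pressure. The viscosity $\nu>0$ is fixed, and the resistivity $\eta$ tends to zero.

The formal limit $\eta=0$ is the viscous non-resistive system. It is locally well-posed for regular data \cite{FMRR}. Small regular perturbations of a uniform magnetic field give global solutions in the plane \cite{LXZ,RWXZ}, in the whole space \cite{AZ}, in a slab \cite{TW} and, under a symmetry condition, on the torus \cite{PZZ}. Zhang \cite{Z} and Jiang--Jiang \cite{JJ} treated large two-dimensional perturbations of a strong field, and \cite{JJ} also gives decay rates for such perturbations. Recent work includes \cite{JXY,CL} on the periodic problem and \cite{BGG} on norm inflation.

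These works take the non-resistive system as given. We ask whether it accounts for the energy and for the motion of a fluid whose resistivity is small but positive.

\subsection{Asymptotic behavior of the dissipation}

The decay results in \cite{RWXZ,JJ} are motivated by a conjecture coming from the work of Califano--Chiuderi \cite{CC}: the rate at which a conducting fluid loses energy should not depend on its resistivity. Those results confirm one form of the conjecture, since they show that viscosity alone damps the perturbation. The stronger form concerns the Ohmic dissipation itself,
\begin{equation}\label{joule}
\mathcal{J}^\eta(T):=\eta\int_0^T\|\nabla M\|_{L^2}^2\dd t,
\end{equation}
and asks whether it can stay bounded away from zero as $\eta\to0$. This is called anomalous dissipation.

Anomalous dissipation has been proved for passive scalars in rough prescribed flows \cite{DEIJ,CCS,AV,JS}, and for the forced Navier--Stokes equations as the viscosity vanishes \cite{BDL,Ch,JS,CP}. For ideal MHD, convex integration gives weak solutions that do not conserve energy \cite{FLS,GS}, but does not produce them as limits of solutions of \eqref{mhd}. See \cite{NTT} for the limit in which $\nu$ and $\eta$ both vanish.

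The mechanism behind the scalar and Navier--Stokes examples is not available when $\nu$ is fixed. The velocity is then bounded in $L^2_tH^1_x$, and the DiPerna--Lions theory \cite{DL} excludes anomalous dissipation of a bounded passive scalar. We know of no earlier example of an Ohmic anomaly at fixed viscosity.

We prove that such an anomaly occurs, with no force, with no boundary, and for a single finite-energy initial datum. It can be almost total. Given $T>0$ and $\sigma>0$, we find a perturbation of a uniform field, with energy $E_0>0$, such that
\[
\limsup_{\eta\to0}\mathcal{J}^\eta(T)\geqslant(1-\sigma)E_0 .
\]
See Theorem \ref{thm1}, and Theorem \ref{thm2} for small perturbations.

\subsection{Asymptotic behavior of the solutions}

If the non-resistive system has a smooth solution on $[0,T]$, an energy estimate shows that the solutions of \eqref{mhd} with the same data converge to it, and that $\mathcal{J}^\eta(T)=O(\eta)$. For data of finite energy, one might hope that the limit $\eta\to0$ at least selects one weak solution. Theorem \ref{thm3} shows that it does not. The corresponding lack of selection for passive scalars is due to Colombo--Crippa--Sorella \cite{CCS}.

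Our results have three limitations. The initial magnetic field is square integrable but unbounded. The anomaly occurs along a sequence of resistivities, and not along every sequence. Finally, the solutions depend on two space variables but have three components, as in \cite{JY,BDL}, so the purely planar problem is not settled here.

Section \ref{s2} states the theorems and a quantitative proposition that implies them. That proposition is proved in Section \ref{s3}, and the theorems in Section \ref{s4}. Section \ref{s5} proves the result on merging islands that is used in Section \ref{s3}.

\section{Main results}\label{s2}

Let $\bar M\in\mathbb{R}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. We look for solutions of the form $v=(u,w)$, $M=(B,\bar M+b)$, $B=\nabla^\perp\psi$, which do not depend on $x_3$. Then \eqref{mhd} splits into the two-dimensional MHD system
\begin{equation}\label{hor}
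\begin{cases}
u_t+u\cdot\nabla u+\nabla p-\nu\Delta u=B\cdot\nabla B,\qquad \dv u=0,\\
\psi_t+u\cdot\nabla\psi-\eta\Delta\psi=0
\end{cases}
\end{equation}
and the linear system
\begin{equation}\label{ver}
\begin{cases}
w_t+u\cdot\nabla w-\nu\Delta w=B\cdot\nabla b,\\
b_t+u\cdot\nabla b-\eta\Delta b=B\cdot\nabla w
\end{cases}
\end{equation}
on $\T^2$. The initial data are
\begin{equation}\label{data}
v^0=\lambda\cos(2\pi x_1)\,e_3,\qquad M^0=(\nabla^\perp\psi^0,\bar M),\qquad \psi^0\in H^1(\T^2),\quad\lambda\in\mathbb{R}.
\end{equation}

We use the following notation.
\begin{enumerate}
\item[(1)] $\|\cdot\|$ is the norm of $L^2$ on the torus, $L^pX:=L^p(0,T;X)$, and $\kappa:=2\pi$.
\item[(2)] On a disc or an annulus, $(\rho,\theta)$ are polar coordinates about its center, with unit vectors $e_\rho$ and $e_\theta$.
\item[(3)] $C_0$ denotes an absolute constant, and $C_T$ a constant depending only on $T$.
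\item[(4)] A function on $\T^2$ is \emph{static} if it is a finite sum of smooth functions with disjoint supports, each of which is radial about some point and supported at distance less than $1/2$ from it. If $\psi$ is static, then $B\cdot\nabla B$ is a gradient, so $(0,\psi)$ is a steady solution of \eqref{hor} with $\eta=0$.
\end{enumerate}

For $\eta>0$, the system \eqref{hor} has a unique global solution with $(u,B)\in C_tL^2\cap L^2_tH^1$, and this solution is smooth for $t>0$ \cite{ST}. Since $u,B\in L^4_{t,x}$, the same holds for \eqref{ver}. We have
\begin{align}
\tfrac12\|(u,B)(t)\|^2+\int_0^t\big(\nu\|\nabla u\|^2+\eta\|\nabla B\|^2\big)&=\tfrac12\|\nabla\psi^0\|^2,\label{eh}\\
\tfrac12\|(w,b)(t)\|^2+\int_0^t\big(\nu\|\nabla w\|^2+\eta\|\nabla b\|^2\big)&=\tfrac12\|v^0\|^2.\label{ev}
\end{align}
We denote the resulting solution of \eqref{mhd} by $(v^\eta,M^\eta)$, and its Ohmic dissipation \eqref{joule} by $\mathcal{J}^\eta(T)$.

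\subsection{Anomalous Ohmic dissipation}

\begin{thm}\label{thm1}
Let $\nu,T>0$ and $\sigma\in(0,1)$. There are $\psi^0\in H^1(\T^2)\cap C^0(\T^2)$ and positive sequences $\eta_n\to0$, $\eta_n'\to0$ such that, for all $\lambda,\bar M\in\mathbb{R}$, the solutions with data \eqref{data} satisfy
\[
\liminf_{n\to\infty}\mathcal{J}^{\eta_n}(T)\geqslant\frac{1-\sigma}{2}\|v^0\|^2,\qquad
\lim_{n\to\infty}\mathcal{J}^{\eta_n'}(T)=0 .
\]
\end{thm}

\begin{rem}
The function $\psi^0$ does not depend on $\lambda$. For large $\lambda$, the lower bound therefore exceeds $(1-2\sigma)E_0$, where $E_0=\frac12\|(v^0,M^0-\bar Me_3)\|^2$ is the whole energy of the perturbation.
\end{rem}

\begin{thm}\label{thm2}
Let $\nu,T,\sigma>0$. There are $\psi^0\in H^1(\T^2)\cap C^0(\T^2)$ with $\|\nabla\psi^0\|\leqslant\sigma$, a constant $c>0$, and positive sequences $\eta_n\to0$, $\eta_n'\to0$ such that, for all $\lambda,\bar M\in\mathbb{R}$,
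\[
\liminf_{n\to\infty}\mathcal{J}^{\eta_n}(T)\geqslant c\|v^0\|^2,\qquad
\lim_{n\to\infty}\mathcal{J}^{\eta_n'}(T)=0 .
\]
\end{thm}

\subsection{Non-uniqueness of the zero-resistivity limit}

A \emph{finite-energy weak solution} of the non-resistive system is a pair $(v,M)$, weakly continuous from $[0,T]$ to $L^2$ and with $v\in L^2H^1$, that solves \eqref{mhd} with $\eta=0$ in the sense of distributions, attains the initial data, and satisfies
\begin{equation}\label{ei}
\tfrac12\|(v,M)(t)\|^2+\nu\int_0^t\|\nabla v\|^2\leqslant\tfrac12\|(v^0,M^0)\|^2,\qquad 0\leqslant t\leqslant T .
\end{equation}

\begin{thm}\label{thm3}
The data in Theorems \ref{thm1} and \ref{thm2} can be chosen so that the following holds whenever $\lambda\neq0$. After passing to subsequences, $(v^{\eta_n},M^{\eta_n})$ and $(v^{\eta_n'},M^{\eta_n'})$ converge, weakly in $L^2$ at each $t\in[0,T]$, to two different finite-energy weak solutions of the non-resistive system with the same data \eqref{data}. For the first of them, \eqref{ei} is strict at $t=T$.
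\end{thm}

\subsection{A quantitative statement and the idea of its proof}

If $(v,M)$ solves \eqref{mhd} with coefficients $(1,\eta)$, then $\nu(v,M)(x,\nu t)$ solves it with coefficients $(\nu,\nu\eta)$. Also, \eqref{ver} is linear. Hence \emph{from now on $\nu=\lambda=1$}. Given $\psi^0$ and $\eta$, put
\begin{gather*}
\I_1=\Big(\eta\int_0^T\|\nabla b\|^2\dd t\Big)^{1/2},\qquad
\I_2=\sup_{t\leqslant T}\Big|2\int w\cos\kappa x_1\dd x-e^{-\kappa^2t}\Big|,\\
\I_3=\sup_{t\leqslant T}\|\psi(t)-\psi^0\| .
\end{gather*}
For $\mu,\omega>0$, let $(\alpha,\beta)$ solve
\begin{equation}\label{ode}
\alpha'=-\kappa^2\alpha-\kappa\omega e^{-\mu t}\beta,\qquad
\beta'=-\mu\beta+\kappa\omega e^{-\mu t}\alpha,\qquad(\alpha,\beta)(0)=(1,0).
\end{equation}
These are the equations of an Alfv\'en wave on a field of strength $\omega e^{-\mu t}$, with Ohmic damping at the rate $\mu$. The next result says that \eqref{ver} can imitate this wave at arbitrarily small resistivity.

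\begin{pro}\label{main}
Let $T,\mu,\omega,\E,\sigma'>0$. There are $\psi^0\in H^1\cap C^0$ with $\|\nabla\psi^0\|^2\leqslant6\E$ and positive sequences $\eta_n\to0$, $\eta_n'\to0$ with the following properties.
\begin{enumerate}
\item[(a)] For $\eta=\eta_n$,
\[
\Big|\I_1-\Big(\frac\mu2\int_0^T\beta^2\dd t\Big)^{1/2}\Big|\leqslant C_T\,\omega^2\E^{-1/2}+\sigma' .
\]
\item[(b)] For $\eta=\eta_n'$, we have $\I_2\leqslant\sigma'$, and $\I_1\to0$ as $n\to\infty$.
\item[(c)] $\I_3\to0$ along both sequences.
\end{enumerate}
\end{pro}

We briefly describe the construction. A radial function $\psi$ is a magnetic island with circular field lines. In \eqref{ver} it resists any variation of $w$ along those circles. Two nearly touching islands are strongly coupled by the viscous fluid between them, as in Keller's analysis of nearly touching conductors \cite{Ke}. A chain of islands can therefore carry a vertical force of order one.

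We place islands on the complementary intervals of a Cantor set. The function $w$ can be constant on every island and still vary along the chain, like a devil's staircase, at a small viscous cost. This is the geometry of the fractal examples of the Lavrentiev phenomenon \cite{FMM,BDS}, which extend an example of Zhikov \cite{Zh}. At the $n$-th level the gradient of $w$ is very large in the remaining gaps. A magnetic link of very small energy in each gap can then absorb an energy of order one. If the link oscillates on the scale $\sqrt{\eta_n}$, it turns that energy into Joule heat.

To use one datum for all $n$, we must prevent the links of level $n$ from blocking the chain when $\eta\ll\eta_n$. For this reason we replace each link by an array of tiny disjoint islands. At $\eta=\eta_n$ they merge into the link, and at much smaller $\eta$ they stay apart.

\section{Proof of Proposition \ref{main}}\label{s3}

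In this section $C$ depends only on $T$, $\mu$ and $\omega$.

\subsection{Preliminaries}

\begin{lem}\label{energy}
Let $\eta\geqslant0$, let $u,B$ be smooth and divergence-free, and let $(w,b)$ be a smooth solution of \eqref{ver}. Suppose that Lipschitz functions $w^a,b^a$ satisfy
\begin{align*}
w^a_t+u\cdot\nabla w^a-\Delta w^a-B\cdot\nabla b^a&=R_1,\\
b^a_t+u\cdot\nabla b^a-\eta\Delta b^a-B\cdot\nabla w^a&=R_2+\sqrt\eta\dv R_3 .
\end{align*}
Then $(\tilde w,\tilde b)=(w-w^a,b-b^a)$ satisfies
\[
\|(\tilde w,\tilde b)\|_{L^\infty L^2}+\|(\nabla\tilde w,\sqrt\eta\nabla\tilde b)\|_{L^2L^2}
\leqslant C_T\big(\|(\tilde w,\tilde b)(0)\|+\|R_1\|_{L^2H^{-1}}+\|(R_2,R_3)\|_{L^2L^2}\big).
\]
\end{lem}
\begin{proof}
Test the equations for the difference with $(\tilde w,\tilde b)$. The terms containing $u$ and $B$ cancel, and Gronwall's lemma applies.
\end{proof}

\begin{lem}\label{cont}
For fixed $\eta>0$, the quantities $\I_1,\I_2,\I_3$ are continuous functions of $\psi^0$ on the set $\{\|\nabla\psi^0\|^2\leqslant6\E\}$, equipped with the $L^2$ distance.
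\end{lem}
\begin{proof}
Take a convergent sequence of data in this set. By \eqref{eh} and \eqref{ev}, the functions $(u,B,w,b)$ are bounded in $L^\infty L^2\cap L^2H^1$, so their time derivatives are bounded in $L^2H^{-1}$. By compactness and uniqueness they converge to the solution with the limiting datum, weakly in $L^2H^1$ and strongly in $L^2L^2\cap C_tH^{-1}$. Since the mean of $\psi$ is conserved, $\I_2$ and $\I_3$ converge. The three terms on the left of \eqref{ev} are weakly lower semicontinuous and have a constant sum. Hence each of them converges, and so does $\I_1$.
\end{proof}

The following result, proved in Section \ref{s5}, provides the islands that merge into a link.

\begin{pro}\label{switch}
Let $0<4d\leqslant r<1/2$, let $A\geqslant1$, and let $m\geqslant2$ be an even integer. Let $E$ be a finite union of disjoint annuli of the form $\{r-2d<\rho<r-d\}$, and put $s=\log(\rho/r)$ on each of them. Let $a=a(s)$ be smooth and compactly supported in $E$, with $|a|\leqslant A$. Let $\psi^P$ be static, with support disjoint from $E$. For small $\ve>0$ with $1/\ve\in\mathbb{N}$, put
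\[
\eta=\mu r^2\ve^2,\qquad\psi^W=r\ve\,a\cos(s/\ve).
\]
Then there is a static function $\psi^D$, depending on $\ve$, with the following properties.
\begin{enumerate}
\item[(1)] It is supported in finitely many closed discs, called \emph{dots}. The closed concentric discs of twice the radius are disjoint, lie in $E$, and do not meet the horizontal line through the center of their annulus. Moreover, $|\psi^D|\leqslant C_0Ar\ve$ and $|\nabla\psi^D|\leqslant C_0Am$.
\item[(2)] As $\ve\to0$, the solution of \eqref{hor} with data $(0,\psi^P+\psi^D)$ satisfies $\|(u,\psi-\psi^P)\|_{L^\infty L^2}\to0$. With $\psi^e=\psi-\psi^P-e^{-\mu t}\psi^W$,
\begin{equation}\label{sw}
\limsup_{\ve\to0}\frac1\eta\int_0^T\big(\|\psi^e\|^2+t\|u\|^2\big)\dd t\leqslant C|E|\Big(\frac{A^4}{m}+\frac{A^2d^2}{r^2}\Big).
\end{equation}
\end{enumerate}
\end{pro}

\subsection{Construction of the chains}

Fix a small $\delta>0$ and an integer $J\geqslant\delta^{-2}$. The circles $\{x_2=j/J\}$ are called \emph{rows}. We perform the same construction near every row, and write formulas for the row $x_2=0$. Fix $\chi\in C_c^\infty(1,2)$ with $\int\chi'^2=1$. Fix also a smooth cutoff $\chi_0$, with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\cl(z)=\max\{-1,\min\{z,1\}\}$.

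The construction proceeds in stages. After stage $n$, a row is divided into $N_n$ intervals of a common length $g_n$, called \emph{gaps}, and $N_n-1$ other intervals. The closed discs having these other intervals as diameters are called \emph{beads}. A bead created at stage $i$ has \emph{generation} $i$. We put
\[
L_n=N_ng_n,\qquad\ell_n=g_nN_n^{-2},\qquad d_n=g_nN_n^{-4}.
\]
The \emph{staircase} $f_n$ is the continuous function with $f_n(0)=0$ that is constant on the diameter of each bead and affine, with increment $1/N_n$, on each gap.

A bead of radius $r$ and generation $i$ receives, at every stage $j\geqslant i$, the \emph{ring function}
\begin{equation}\label{ring}
\sqrt{\mathcal{T}_{ij}d_j}\;\chi\Big(\frac{r-\rho}{d_j}\Big),\qquad
\mathcal{T}_{ii}=\frac{\E}{J},\qquad\mathcal{T}_{ij}=\frac{2^{-j}\E}{J}\quad(j>i).
\end{equation}
The square of its gradient is $\mathcal{T}_{ij}\varpi_j$, where $\varpi_j(\rho)=d_j^{-1}\chi'((r-\rho)/d_j)^2$ is a probability density in $\rho$.

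After stage $n$ we also have finitely many dots, a static function $\Psi_n$, a Lipschitz function $\xi_n$ and a number $\varsigma_n>0$, such that:
\begin{enumerate}
\item[(H1)] $\Psi_n$ is the sum of all ring functions with $j\leqslant n$ and of functions $\psi^D_1,\dots,\psi^D_n$ supported in the dots, with $\|\nabla\psi^D_j\|^2\leqslant2^{-j}\E$. All these functions have disjoint supports.
\item[(H2)] $\xi_n-x_1$ is periodic, $\xi_n$ is constant on each bead and on each dot, and
\[
\|\xi_n-x_1\|_{L^\infty}+\|\nabla\xi_n-e_1\|\leqslant(1-2^{-n})\delta .
\]
\item[(H3)] Some horizontal strip around the row meets no dot, and $\xi_n=f_n(x_1)$ on it.
\end{enumerate}
The diameters of the beads in a row add up to at most $1$. So (H1) implies
\begin{equation}\label{budget}
\|\nabla\Psi_n\|^2\leqslant\tfrac32\pi\E+\E\leqslant6\E .
\end{equation}

We start with the single gap $[0,1]$, and with $\Psi_0=0$, $\xi_0=x_1$, $\varsigma_0=1$. Suppose that stage $n-1$ is complete. At stage $n$ we choose, in this order, a large integer $k$, a small $\ve$, a small $\eta_n'$ and a small $\varsigma_n$. The constants in $\lesssim$ may depend on everything fixed before stage $n$, but not on $k$ or $\ve$. The constants in $O(\ve)$ may also depend on $k$.

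We make $25$ successive \emph{cuts}. The first cut divides each gap into $2k-1$ equal intervals, which are alternately gaps and diameters of new beads, beginning and ending with a gap. Each of the other $24$ cuts replaces every gap, of length $g$ say, by its two end intervals of length $k^{-1/2}g$, and puts a new bead on the middle interval. Thus
\begin{equation}\label{NL}
N_n=2^{24}kN_{n-1},\qquad L_n\leqslant2^{24}k^{-12}.
\end{equation}
The new beads have diameters between $g_n$ and $g_{n-1}/k$. For large $k$ they lie in the strip given by (H3) at stage $n-1$.

Let $\psi^P$ be the sum of $\Psi_{n-1}$ and of the ring functions with $j=n$ on all beads, old and new. It is static, and $\|\psi^P-\Psi_{n-1}\|_{L^\infty}\lesssim\sqrt{d_n}\to0$ as $k\to\infty$. Put $P=\nabla^\perp\psi^P$.

The discs having the gaps of stage $n$ as diameters are called \emph{links}. Along a row, consecutive beads and links are tangent. Let $E$ be the union of the annuli $\{r-2d_n<\rho<r-d_n\}$ in the links, where $r=g_n/2$. Define
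\begin{equation}\label{Kg}
K=\Big(\frac{\pi L_n}{4Jd_n}\Big)^{1/2}\chi'\Big(\frac{r-\rho}{d_n}\Big),\qquad
\gamma=-\frac{2K}{\pi L_n}\cl\Big(\frac{x_2}{\ell_n}\Big)\qquad\text{on }E,
\end{equation}
and $K=\gamma=0$ elsewhere. Then
\begin{equation}\label{Kb}
|E|\lesssim L_nd_n,\qquad\|K\|_{L^\infty}^2\lesssim L_n/d_n\lesssim k^5,\qquad\|\gamma\|_{L^\infty}^2\lesssim(L_nd_n)^{-1}.
\end{equation}
The integrals of $(2K/\pi L_n)^2$ and of $\gamma^2$ over one link are at most $1/(JN_n)$. Both equal $(1+o(1))/(JN_n)$ as $k\to\infty$. In particular $\|\gamma\|\leqslant1$.

We apply Proposition \ref{switch} with $d=d_n$ and
\[
a=-\sqrt2\,\omega\,(\rho/r)K,\qquad A=1+\|a\|_{L^\infty},\qquad m=2k^{11}.
\]
We call the resulting function $\psi_n^D$, and put $\Psi_n=\psi^P+\psi^D_n$ and $\eta_n=\mu r^2\ve^2$. By \eqref{NL} and \eqref{Kb},
\[
\|\nabla\psi_n^D\|^2\lesssim m^2L_n^2\lesssim k^{-2}.
\]
So (H1) holds for large $k$. For large $k$ and small $\ve$ we also have
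\begin{equation}\label{incr}
\|\Psi_n-\Psi_{n-1}\|_{L^\infty}\leqslant\varsigma_{n-1}.
\end{equation}
Since $A^4/m\lesssim k^{-1}$ and $A^2d_n^2/r^2\lesssim k^{-3}$, the estimate \eqref{sw} becomes
\begin{equation}\label{sw2}
\limsup_{\ve\to0}\frac1{\eta_n}\int_0^T\big(\|\psi^e\|^2+t\|u\|^2\big)\dd t\lesssim k^{-1}L_nd_n .
\end{equation}

\subsection{A coordinate that is constant on the islands}

\begin{lem}\label{flat}
For large $k$ there is a Lipschitz function $\xi$, independent of $\ve$, such that $\xi-x_1$ is periodic, $P\cdot\nabla\xi=0$, and
\begin{equation}\label{xi}
\|\xi-x_1\|_{L^\infty}+\|\nabla\xi-e_1\|\leqslant\delta,\qquad
\|\nabla\xi\|_{L^\infty}\lesssim L_n^{-1},\qquad
\|Ke_\theta\cdot\nabla\xi-\gamma\|\leqslant\delta .
\end{equation}
Moreover,
\begin{equation}\label{half}
\Big|\int\gamma^2\sin^2\kappa x_1\dd x-\frac12\Big|\leqslant C_0\delta,
\end{equation}
and for every small $\ve$ there is a function $\xi_n$ satisfying \textup{(H2)} and \textup{(H3)}.
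\end{lem}
\begin{proof}
(1) We modify $\xi_{n-1}$ once at each cut. Suppose that a cut produces $N$ gaps of length $g$ and new beads of diameter $h$. Then $g\leqslant h\leqslant k^{1/2}g$ and $N\geqslant k$. Let $f^-$ and $f^+$ be the staircases before and after the cut. We add the function
\[
\chi_0(x_2/h)\,(f^+-f^-)(x_1).
\]
The difference $f^+-f^-$ is bounded by $1/N$. It is supported in the previous gaps, whose total length is at most $2Nh$. Its derivative is bounded by $1/(Ng)$, and the square of its derivative has integral at most $4/(Ng)$. Hence the added function has gradient at most $C_0/(Ng)\leqslant C_0/L_n$. Its Dirichlet integral, summed over the rows, is at most
\[
C_0J\Big(\frac{h}{Ng}+\frac1N\Big)\lesssim k^{-1/2}.
\]
It vanishes on all earlier beads and, for large $k$, on all earlier dots. The diameter $h$ decreases from cut to cut, so after each cut the modified function equals $f^+(x_1)$ on $|x_2|\leqslant h$. In particular it is constant on each new bead.

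Call the final function $\hat\xi$. It is constant on each bead and each old dot, it equals $f_n(x_1)$ on $|x_2|\leqslant g_n$, and
\[
\|\hat\xi-\xi_{n-1}\|_{L^\infty}+\|\nabla(\hat\xi-\xi_{n-1})\|\lesssim k^{-1/4}.
\]
Thus $|f_n-x_1|\leqslant\delta$, and the $l$-th link of a row lies in $|x_1-l/N_n|\leqslant\delta+1/N_n$. Each link carries $(1+o(1))/(JN_n)$ of the integral of $\gamma^2$, which proves \eqref{half}.

(2) Choose $q\in C_c^\infty(0,\pi)$, depending only on $\delta$, with $\int q=\pi$ and $\|q-1\|_{L^2(0,\pi)}\leqslant\delta$. Define a smooth function $Q$ on $[-1,1]$ by $Q(\cos\theta)=1-\frac2\pi\int_0^\theta q$. Then $Q(\pm1)=\pm1$. Over each gap $[c-r,c+r]$ put
\[
\xi=\hat\xi+\frac{\chi_0(x_2/g_n)}{2N_n}\Big(Q\Big(\frac{x_1-c}{r}\Big)-\frac{x_1-c}{r}\Big),
\]
and put $\xi=\hat\xi$ elsewhere. The correction is $\lesssim1/N_n$, has gradient $\lesssim1/L_n$, and has Dirichlet integral $\lesssim1/N_n$. It vanishes on the beads and on the old dots. This gives $P\cdot\nabla\xi=0$ and the first two bounds in \eqref{xi}. On a link,
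\[
Ke_\theta\cdot\nabla\xi-\gamma=-\frac{2K}{\pi L_n}\Big(\frac\pi2\sin\theta\;Q'\Big(\frac\rho r\cos\theta\Big)-\cl\Big(\frac{\rho\sin\theta}{\ell_n}\Big)\Big).
\]
As $k\to\infty$, we have $\rho/r\to1$ on $E$ and $r/\ell_n\to\infty$. So the squared $L^2$ norm of this function tends to $\pi^{-1}\|q-1\|^2_{L^2(0,\pi)}<\delta^2$.

(3) For each new dot, with center $x_*$ and radius $r_*$, subtract from $\hat\xi$ the function
\[
\chi_0(|x-x_*|/r_*)\,\big(\hat\xi(x)-\hat\xi(x_*)\big).
\]
Call the result $\xi_n$. On the links, $\hat\xi$ is affine with slope $1/L_n$. The subtracted functions have disjoint supports, which lie in the links and miss the row. They are bounded by $1/N_n$, and their total Dirichlet integral is at most $C_0JN_ng_n^2/L_n^2=C_0J/N_n$. Hence (H2) and (H3) hold for large $k$, uniformly in $\ve$.
\end{proof}

\subsection{Transmission of the force along a chain}

\begin{lem}\label{flux}
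There is a divergence-free field $\Sigma\in L^2$ of the form
\[
\Sigma=\varphi P+K\gamma\,e_\theta+\Sigma^{\rm v},
\]
where $\varphi$ is Lipschitz and supported in the beads, $\|\varphi\|\leqslant C_0\E^{-1/2}$ and $\|\Sigma^{\rm v}\|\leqslant C_0\delta$. Its first component is $\Sigma_1=1+\partial_2\Lambda$, with $\Lambda$ periodic and $|\Lambda|\leqslant\delta$.
\end{lem}
\begin{proof}
We obtain $\Sigma$ by averaging closed curves. Let $\tau$ be uniformly distributed on $[-1,1]$, and let $z\in(1,2)$ be independent of $\tau$, with density $\chi'^2$. In a disc of radius $r$, \emph{circle $j$} means the concentric circle of radius $r-zd_j$. This radius has density $\varpi_j$.

The curve crosses a bead of generation $i$ as follows. It enters on the left half of circle $n$, at height $\tau\ell_n$. For $j=n,\dots,i+1$ in turn, it follows circle $j$ from height $\tau\ell_j$ to height $\tau\ell_{j-1}$, and then moves horizontally inward to circle $j-1$. It then follows circle $i$ over the top if $\tau>0$, or under the bottom if $\tau<0$. Its right half is the mirror image of its left half. A link is crossed in the same way as a bead of generation $n$. Consecutive discs are joined by horizontal segments at height $\tau\ell_n$.

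The resulting closed curve is a graph $x_2=Y(x_1)$, which we orient to the right. Let $\Sigma$ be $1/J$ times the sum over the rows of the expectation of its unit tangent times arc length. Then $\dv\Sigma=0$, and $\Sigma_1$ is the expectation of $J^{-1}\sum_j\delta_{\{x_2=j/J+Y(x_1)\}}$. Integrating $\Sigma_1-1$ in $x_2$ gives $\Lambda$, with $|\Lambda|\leqslant1/J$.

The arcs on circle $j$ of a disc of generation $i$ contribute $-\varpi_jG_{ij}e_\theta/(2J)$, where
\[
G_{ii}=\cl(x_2/\ell_i),\qquad G_{ij}=\cl(x_2/\ell_j)-\cl(x_2/\ell_{j-1})\quad(j>i).
\]
On the links this equals $K\gamma e_\theta$, by \eqref{Kg}. On a ring of a bead it equals $\varphi P$, with
\[
\varphi=-\frac{G_{ij}}{2J\mathcal{T}_{ij}}\,P\cdot e_\theta,\qquad\varphi^2=\frac{\varpi_jG_{ij}^2}{4J^2\mathcal{T}_{ij}} .
\]
We have $|G_{ij}|\leqslant1$, and for $j>i$ the function $G_{ij}$ vanishes when $|x_2|\geqslant\ell_{j-1}$. A row has fewer than $N_{j-1}$ beads of generation less than $j$. Using \eqref{ring} and $N_j\ell_j\leqslant N_j^{-2}\leqslant2^{-48j}$, we find
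\[
\|\varphi\|^2\leqslant\frac{C_0}{\E}\Big(1+\sum_{j\geqslant2}2^jN_{j-1}\ell_{j-1}\Big)\leqslant\frac{C_0}{\E}.
\]

The horizontal segments give $\Sigma^{\rm v}$. In each row there are at most $2N_j$ segments at height $\tau\ell_j$. Each has length at most $C_0d_j$, because the discs involved have radius at least $g_j/2$ and $\ell_j^2=g_jd_j$. For fixed $z$, their average over $\tau$ is the field $e_1/(2J\ell_j)$ on a set of total area at most $C_0JN_jd_j\ell_j$. Its squared $L^2$ norm is at most $C_0N_jd_j/(J\ell_j)=C_0/(JN_j)$. Minkowski's inequality gives $\|\Sigma^{\rm v}\|\leqslant C_0J^{-1/2}\sum_jN_j^{-1/2}\leqslant C_0\delta$.
\end{proof}

\subsection{Estimates at the resistivity $\eta_n$}

\begin{lem}\label{on}
If $k$ is large, then the solution with $\psi^0=\Psi_n$ and $\eta=\eta_n$ satisfies
\[
\limsup_{\ve\to0}\Big|\I_1-\Big(\frac\mu2\int_0^T\beta^2\dd t\Big)^{1/2}\Big|\leqslant C_T\,\omega^2\E^{-1/2}+C\delta .
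\]
\end{lem}
\begin{proof}
From \eqref{ode} we get
\begin{equation}\label{ab}
\alpha^2+\beta^2\leqslant1,\qquad|\beta|\leqslant\kappa\omega\min\{t,1/\mu\},\qquad|(e^{-\mu t}\beta)'|\leqslant3\kappa\omega .
\end{equation}
Put $S=\sqrt2\sin(s/\ve)$ on $E$. We apply Lemma \ref{energy} to $w^a=\alpha\cos\kappa\xi$ and $b^a=b^L+b^P$, where
\[
b^L=-\beta\sin(\kappa x_1)\,\gamma S,\qquad b^P=-\omega e^{-\mu t}\beta\sin(\kappa x_1)\,\varphi .
\]
The initial error is at most $C_0\delta$. We write $B=\bar B+\nabla^\perp\psi^e$, where
\[
\bar B=P+e^{-\mu t}\nabla^\perp\psi^W=P+\omega e^{-\mu t}KS\,e_\theta+O(\ve).
\]
Since $\gamma$ and $\varphi$ are Lipschitz and $\nabla s=e_\rho/\rho$,
\begin{equation}\label{gradb}
\sqrt\eta\,\nabla b^a=-\sqrt{2\mu}\,\beta\sin(\kappa x_1)\,\gamma\cos(s/\ve)\,\frac r\rho\,e_\rho+\beta\,O(\ve).
\end{equation}

(1) \emph{The terms containing $u$ and $\psi^e$.} By \eqref{Kb}, \eqref{xi}, \eqref{ab} and \eqref{gradb}, for small $\ve$,
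\[
\|\nabla w^a\|_{L^\infty}^2\lesssim L_n^{-2}\leqslant(L_nd_n)^{-1},\qquad\eta\|\nabla b^a\|_{L^\infty}^2\lesssim t^2(L_nd_n)^{-1}.
\]
We use the identity $\nabla^\perp\psi^e\cdot\nabla F=-\dv(\psi^e\nabla^\perp F)$. We count $\nabla^\perp\psi^e\cdot\nabla b^a$ in $R_1$, the term $u\cdot\nabla b^a$ in $R_2$, and $\nabla^\perp\psi^e\cdot\nabla w^a$ in $R_3$. By \eqref{sw2},
\[
\limsup_{\ve\to0}\big\|\big(\psi^e\nabla b^a,\ u\cdot\nabla b^a,\ \eta^{-1/2}\psi^e\nabla w^a\big)\big\|_{L^2L^2}\lesssim k^{-1/2}.
\]
The left side is therefore at most $\delta$ for large $k$. Also, $u\cdot\nabla w^a\to0$ in $L^2L^2$.

(2) \emph{The rest of the first equation.} By \eqref{xi},
\[
\|w^a_t-\Delta w^a-(\alpha'+\kappa^2\alpha)\cos\kappa x_1\|_{H^{-1}}\leqslant C\delta .
\]
Since $S^2=1-\cos(2s/\ve)$, Lemma \ref{flux} gives
\[
b^a\bar B=-\omega e^{-\mu t}\beta\sin(\kappa x_1)\big(\Sigma-\Sigma^{\rm v}-K\gamma\cos(2s/\ve)\,e_\theta\big)+O(\ve).
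\]
As $e_\theta\cdot\nabla s=0$, the divergence of the oscillating term is $\cos(2s/\ve)$ times a bounded function independent of $\ve$. It tends to zero weakly in $L^2$, and hence strongly in $H^{-1}$. Moreover,
\[
\dv(\sin(\kappa x_1)\Sigma)=\kappa\cos\kappa x_1+\kappa\,\partial_2(\Lambda\cos\kappa x_1).
\]
Therefore $\bar B\cdot\nabla b^a$ differs from $-\kappa\omega e^{-\mu t}\beta\cos\kappa x_1$ by at most $C\delta+o(1)$ in $H^{-1}$. The main terms cancel by the first equation in \eqref{ode}.

(3) \emph{The rest of the second equation.} Taking the divergence of \eqref{gradb}, we obtain
\[
\eta\Delta b^a=-\mu(r/\rho)^2b^L+O(\ve)+\sqrt\eta\dv O(\ve).
\]
For large $k$ we have $|(r/\rho)^2-1|\leqslant\delta$ on $E$. By \eqref{ode} and $P\cdot\nabla\xi=0$,
\begin{align*}
b^L_t+\mu b^L&=-\kappa\omega e^{-\mu t}\alpha\,S\sin(\kappa x_1)\,\gamma,\\
\bar B\cdot\nabla w^a&=-\kappa\omega e^{-\mu t}\alpha\,S\sin(\kappa\xi)\,Ke_\theta\cdot\nabla\xi+O(\ve).
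\end{align*}
By \eqref{xi} and $\|\gamma\|\leqslant1$, these two functions differ by at most $C\delta+O(\ve)$ in $L^2$. Finally, \eqref{ab} and Lemma \ref{flux} give $\|b^P_t\|\leqslant C_0\omega^2\E^{-1/2}$.

Lemma \ref{energy} now yields
\[
\limsup_{\ve\to0}\sqrt\eta\,\|\nabla(b-b^a)\|_{L^2L^2}\leqslant C_T\,\omega^2\E^{-1/2}+C\delta .
\]
By \eqref{gradb}, $\eta\|\nabla b^a\|^2\to\mu\beta^2\int(r/\rho)^2\gamma^2\sin^2\kappa x_1\dd x$ uniformly in $t$. The lemma follows from \eqref{half}.
\end{proof}

\subsection{Completion of the proof}

Fix $k$ so large that all the statements above hold. Then fix $\ve$ so small that \eqref{incr} holds, that $\eta_n\leqslant1/n$, and that for the datum $\Psi_n$ and $\eta=\eta_n$,
\begin{equation}\label{P1}
\Big|\I_1-\Big(\frac\mu2\int_0^T\beta^2\dd t\Big)^{1/2}\Big|<C_T\,\omega^2\E^{-1/2}+C\delta,\qquad\I_3<\frac1n .
\end{equation}
This is possible by Lemma \ref{on} and Proposition \ref{switch}, after increasing $C$ by $1$.

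The function $\Psi_n$ is now fixed, smooth and static. So $(0,\Psi_n)$ solves \eqref{hor} with $\eta=0$. With these smooth coefficients, the linear symmetric system \eqref{ver} with $\eta=0$ has a global smooth solution $(w^*,b^*)$, by the usual $H^s$ estimates. By (H2), $\nabla^\perp\Psi_n\cdot\nabla\xi_n=0$. Lemma \ref{energy}, applied with $(w^a,b^a)=(e^{-\kappa^2t}\cos\kappa\xi_n,0)$, shows that
\[
\|w^*-e^{-\kappa^2t}\cos\kappa x_1\|_{L^\infty L^2}\leqslant C\delta .
\]
As $\eta\to0$, the solutions with datum $\Psi_n$ converge to this smooth solution in $L^\infty L^2$, and their Ohmic dissipation tends to zero. This is the standard $L^2$ estimate for the difference of the two solutions. Hence we can fix $\eta_n'\in(0,\eta_n)$ such that, for the datum $\Psi_n$ and $\eta=\eta_n'$,
\begin{equation}\label{P2}
\I_1<\frac1n,\qquad\I_2<C\delta,\qquad\I_3<\frac1n .
\end{equation}

By Lemma \ref{cont}, there is $\varsigma_n\in(0,\varsigma_{n-1}/2]$ such that \eqref{P1} and \eqref{P2} hold for every datum $\psi^0$ with $\|\nabla\psi^0\|^2\leqslant6\E$ and $\|\psi^0-\Psi_n\|\leqslant2\varsigma_n$. This completes stage $n$.

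By \eqref{incr}, the functions $\Psi_n$ converge uniformly to a function $\psi^0$, with $\|\psi^0-\Psi_n\|_{L^\infty}\leqslant2\varsigma_n$. By \eqref{budget}, $\|\nabla\psi^0\|^2\leqslant6\E$. So \eqref{P1} and \eqref{P2} hold for this one datum and for every $n$. The constant $C$ depends only on $T,\mu,\omega$, and we may therefore choose $\delta$ at the outset with $C\delta\leqslant\sigma'$. This proves Proposition \ref{main}. \qed

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}\label{s4}

We first record a consequence of Proposition \ref{main}(c). Along both sequences, $B(t)\rightharpoonup\nabla^\perp\psi^0$ in $L^2$ for each $t\leqslant T$. By \eqref{eh} and weak lower semicontinuity,
\begin{equation}\label{strong}
\|u(t)\|+\|B(t)-\nabla^\perp\psi^0\|\to0\quad(0\leqslant t\leqslant T),\qquad\eta\int_0^T\|\nabla B\|^2\dd t\to0 .
\end{equation}
Hence $\mathcal{J}^\eta(T)=\I_1^2+o(1)$ along both sequences. In particular $\mathcal{J}^{\eta_n'}(T)\to0$.

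\begin{proof}[Proof of Theorem \ref{thm1}]
Let $Z=\alpha^2+\beta^2\leqslant1$. By \eqref{ode},
\begin{align*}
(\alpha\beta)'&=\kappa\omega e^{-\mu t}(\alpha^2-\beta^2)-(\kappa^2+\mu)\alpha\beta,\\
Z'&=-(\kappa^2+\mu)Z+(\mu-\kappa^2)(\alpha^2-\beta^2).
\end{align*}
Fix $\mu$ and let $\omega\to\infty$. Multiplying the first identity by $e^{\mu t}/(\kappa\omega)$ and integrating, we see that $\int_0^t(\alpha^2-\beta^2)\to0$ uniformly on $[0,T]$. The second identity then gives $Z\to e^{-(\kappa^2+\mu)t}$ uniformly. Therefore
\[
\frac\mu2\int_0^T\beta^2\dd t\longrightarrow\frac{\mu}{4(\kappa^2+\mu)}\big(1-e^{-(\kappa^2+\mu)T}\big).
\]
As $\mu\to\infty$, the right side tends to $\frac14=\frac12\|v^0\|^2$. In Proposition \ref{main}, choose $\mu$ large, then $\omega$ large, then $\E$ large, and finally $\sigma'$ small. Part (a) gives $\I_1^2\geqslant(1-\sigma)/4$ for all $\eta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
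Take $\mu=1$ and $\E=\sigma^2/6$. As $\omega\to0$, the function $\beta/\omega$ converges uniformly to the solution of $\beta_1'+\beta_1=\kappa e^{-(1+\kappa^2)t}$, $\beta_1(0)=0$, which is positive for $t>0$. So the main term in Proposition \ref{main}(a) is at least $c_1\omega$ for small $\omega$, where $c_1=c_1(T)>0$. Choose $\omega$ small, and then $\sigma'$ small, so that $C_T\omega^2\E^{-1/2}+\sigma'\leqslant c_1\omega/2$. Then $\I_1\geqslant c_1\omega/2$ for all $\eta_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
In both cases there is $\mathcal{J}_*>0$ such that $\I_1^2\geqslant\mathcal{J}_*$ for all $\eta_n$, and this remains true if $\sigma'$ is decreased.

The pairs $(w,b)$ are bounded in $L^\infty L^2$ and equicontinuous in $H^{-3}$, and $w$ is bounded in $L^2H^1$. So along subsequences they converge in $C_tH^{-1}$, and weakly in $L^2$ at each time. Every nonlinear term in \eqref{hor} and \eqref{ver} is the divergence of a product with a factor $u$ or $B$. These factors converge strongly by \eqref{strong}. Both limits are therefore finite-energy weak solutions of the non-resistive system, with $u=0$ and $B=\nabla^\perp\psi^0$.

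For the limit along $\eta_n$, the identity \eqref{ev} gives
\begin{equation}\label{loss}
\tfrac12\|(w,b)(T)\|^2+\int_0^T\|\nabla w\|^2\dd t\leqslant\tfrac14-\mathcal{J}_* .
\end{equation}
Thus \eqref{ei} is strict at $t=T$. For the limit along $\eta_n'$, the coefficient $\hat w(t)=2\int w\cos\kappa x_1\dd x$ differs from $e^{-\kappa^2t}$ by at most $\sigma'$. For this limit, the left side of \eqref{loss} is at least
\[
\tfrac14\hat w(T)^2+\tfrac12\kappa^2\int_0^T\hat w^2\dd t\geqslant\tfrac14-C_T\sigma' .
\]
The two limits are different once $C_T\sigma'<\mathcal{J}_*$.
\end{proof}

\section{Merging of magnetic islands}\label{s5}

We now prove Proposition \ref{switch}. We first study the merging in a periodic cell. We then build an approximate solution from the cell solution, and control the error by a stability estimate.

We write $\{F,G\}=\nabla^\perp F\cdot\nabla G$. Fix a smooth radial function $\vartheta$ on $\mathbb{R}^2\cong\mathbb{C}$, supported in the unit disc, with $\int\vartheta=4\pi^2$. Put $\mathcal{Z}=\frac{2\pi}{m}\big(\mathbb{Z}\times(\mathbb{Z}+\frac12)\big)$.

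\subsection{The cell problem}

On $(\mathbb{R}/2\pi\mathbb{Z})^2$, and for a number $a$ with $|a|\leqslant A$, consider
\begin{equation}\label{cell}
\begin{gathered}
\Theta_t+\{\Phi,\Theta\}=\mu\Delta\Theta,\qquad-\Delta^2\Phi=\{\Theta,\Delta\Theta\},\\
\Theta(y,0)=a\sum_{p\in\mathcal{Z}}\cos p_1\,\vartheta(m(y-p)),
\end{gathered}
\end{equation}
where $\Phi$ has mean zero. This is the two-dimensional resistive MHD system without inertia, with velocity $\nabla^\perp\Phi$ and magnetic field $\nabla^\perp\Theta$. For smooth periodic data it has a unique global smooth solution \cite{MRR}. By linearization, this solution depends smoothly on $a$. By uniqueness, $\Theta$ is even in $y_2$, $\Phi$ is odd in $y_2$, and both have period $2\pi/m$ in $y_2$.

\begin{lem}\label{celllem}
With $C$ depending only on $\mu$ and $T$,
\[
\int_0^{4T}\big(\|\Theta-ae^{-\mu t}\cos y_1\|^2+t\|\nabla\Phi\|^2\big)\dd t\leqslant CA^4/m .
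\]
\end{lem}
\begin{proof}
The maximum principle and the $L^2$ estimate give $|\Theta|\leqslant C_0A$ and $\int_0^\infty\|\nabla\Theta\|^2\dd t\leqslant CA^2$. Moreover, $\|\nabla\Theta(0)\|\leqslant C_0Am$ and
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|\nabla\Theta\|^2+\mu\|\Delta\Theta\|^2+\|\Delta\Phi\|^2=0 .
\]
The symmetries of $\Phi$ imply $\|\nabla\Phi\|\leqslant m^{-1}\|\Delta\Phi\|$. Multiplying the last identity by $t+m^{-2}$ and integrating, we find
\[
\int_0^\infty(t+m^{-2})\|\nabla\Phi\|^2\dd t\leqslant CA^2m^{-2}.
\]
By the Cauchy--Schwarz inequality, $\int_0^{4T}\|\nabla\Phi\|\dd t\leqslant CAm^{-1}\sqrt{\log m}$.

The function $\tilde\Theta=\Theta-ae^{-\mu t}\cos y_1$ has mean zero and solves $\tilde\Theta_t-\mu\Delta\tilde\Theta=-\dv(\Theta\nabla^\perp\Phi)$. Its initial value is
\[
a\cos y_1\Big(\sum_p\vartheta(m(y-p))-1\Big)+O(A/m).
\]
The expression in parentheses is bounded, has mean zero, and has period $2\pi/m$ in both variables. Hence $\|\tilde\Theta(0)\|_{H^{-1}}\leqslant C_0A/m$. The $H^{-1}$ estimate for the heat equation gives
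\[
\int_0^{4T}\|\tilde\Theta\|^2\dd t\leqslant C\Big(\frac Am+A\int_0^{4T}\|\nabla\Phi\|\dd t\Big)^2\leqslant\frac{CA^4}{m}.\qedhere
\]
\end{proof}

\subsection{A stability estimate}

The fields we must handle have gradients of size $\eta^{-1/2}$, so a direct energy estimate loses a factor $e^{C/\sqrt\eta}$. We avoid this loss by using the Lagrangian displacement, as in the linear theory of Frieman--Rotenberg \cite{FR}.

\begin{lem}\label{stab}
Let $\bar u,\bar B$ be smooth divergence-free fields on $\T^2\times[0,T]$, depending on $\eta$, and let $D=\partial_t+\bar u\cdot\nabla$. Suppose that
\[
D\bar u+\nabla\bar p-\Delta\bar u=\bar B\cdot\nabla\bar B+f,\qquad D\bar B-\eta\Delta\bar B=\bar B\cdot\nabla\bar u+g .
\]
Suppose that $\bar u$, $\nabla\bar u$, $\bar B$, $\sqrt\eta\nabla\bar B$, $\bar p$, $\nabla f$ and $\nabla g$ are bounded uniformly in $\eta$, and that $f,g=O(\eta^2)$. Let $(u,B)$ be a smooth solution of \eqref{hor} with $\|(u-\bar u,B-\bar B)(0)\|=O(\eta^2)$. Then
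\[
\|(u-\bar u,B-\bar B)\|_{L^\infty L^2}=O(\eta^{3/2})\qquad\text{as }\eta\to0 .
\]
\end{lem}
\begin{proof}
In this proof $C$ is independent of $\eta$. Let $\tilde u=u-\bar u$ and $\tilde B=B-\bar B$. Define $\zeta$, $V$ and $H$ by
\[
D\zeta=\tilde u+\zeta\cdot\nabla\bar u=:V,\qquad\zeta(0)=0,\qquad H:=\tilde B+\zeta\cdot\nabla\bar B .
\]
Then $\dv\zeta=0$. For any function $F$ and any vector field $G$,
\[
D(\zeta\cdot\nabla F)=\zeta\cdot\nabla DF+\tilde u\cdot\nabla F,\qquad
\zeta\cdot\nabla\dv G=\dv(\zeta\cdot\nabla G-G\cdot\nabla\zeta).
\]
We use the first identity with $F=\bar u_i$ and $F=\bar B_i$. We use the second with $G=\nabla\bar u_i+\bar B_i\bar B-\bar pe_i$ and $G=\nabla\bar B_i$. Adding the equations for $\tilde u$ and $\tilde B$, we obtain
\begin{align*}
DV+\nabla\tilde p-\Delta V&=\dv(H\otimes\bar B+\bar B\otimes H+F_1)\\
&\quad+\dv(\tilde B\otimes\tilde B-\tilde u\otimes\tilde u)+\zeta\cdot\nabla f-f,\\
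DH-\eta\Delta H&=\bar B\cdot\nabla V+H\cdot\nabla\bar u+F_2+\sqrt\eta\dv F_3\\
&\quad+\tilde B\cdot\nabla\tilde u-\tilde u\cdot\nabla\tilde B+\zeta\cdot\nabla g-g,
\end{align*}
where $|F_1|+|F_2|+|F_3|\leqslant C|\nabla\zeta|$.

Let $\mathbb{P}$ be the Leray projection. Since $\dv V=\partial_i\zeta_j\,\partial_j\bar u_i$, we have $\|V-\mathbb{P}V\|_{H^1}\leqslant C\|\nabla\zeta\|$. Put
\[
X=\|\mathbb{P}V\|^2+\|H\|^2+\|\zeta\|_{H^1}^2,\qquad\mathcal{D}=\|\nabla\mathbb{P}V\|^2+\eta\|\nabla H\|^2 .
\]
We test the two equations with $\mathbb{P}V$ and $H$, and estimate $D\zeta=V$ in $H^1$. The quadratic terms are in divergence form, so Young's inequality gives
\[
X'+\mathcal{D}\leqslant CX+C\eta^{-1}\|(\tilde u,\tilde B)\|_{L^4}^4+C\eta^4 .
\]
Now $|\tilde u|+|\tilde B|\leqslant|V|+|H|+C\eta^{-1/2}|\zeta|$. By Ladyzhenskaya's inequality,
\[
\|(\tilde u,\tilde B)\|_{L^4}^4\leqslant C\eta^{-2}X(X+\mathcal{D}).
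\]
For small $\eta$, this term can be absorbed as long as $X\leqslant\eta^{7/2}$. Since $X(0)\leqslant C\eta^4$, Gronwall's lemma and continuity give $X\leqslant C\eta^4$ on $[0,T]$. Finally, $\|(\tilde u,\tilde B)\|^2\leqslant C\eta^{-1}X$.
\end{proof}

\subsection{Proof of Proposition \ref{switch}}

We divide the proof into four steps. In the first three we work on one annulus, with center $c$, and write $x=c+re^{s+i\theta}$. A function of $(s,y)$ that is $2\pi$-periodic in $y$ is regarded as a function of $x$ by setting $y=(s/\ve,\theta/\ve)$. This makes sense because $1/\ve\in\mathbb{N}$.

(1) \emph{The dots.} Identifying $y-p$ with a complex number, put
\[
\Theta^{\rm in}(s,y;\ve)=\sum_{p\in\mathcal{Z},\ |y-p|<2/m}a\big(s-\ve(y_1-p_1)\big)\cos p_1\;\vartheta\Big(m\,\frac{e^{\ve(y-p)}-1}{\ve}\Big).
\]
This function is smooth in $(s,y,\ve)$ for $\ve$ near zero, periodic in $y$, and even in $y_2$. Let $\psi^D=r\ve\,\Theta^{\rm in}$. With $x_p=c+re^{\ve p}$, the term of $\psi^D$ with index $p$ is
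\[
r\ve\,a(\ve p_1)\cos p_1\;\vartheta\Big(\frac{m(x-x_p)}{r\ve e^{\ve p_1}}\Big).
\]
It is exactly radial about $x_p$. In the variable $y$, the doubled dots have radius $(2+O(\ve))/m$, while the spacing of $\mathcal{Z}$ is $2\pi/m$. Since $m$ is even, the points of $\mathcal{Z}$ are at distance at least $\pi/m$ from the lines $y_2\in\pi\mathbb{Z}$. This proves part (1).

(2) \emph{A two-scale expansion.} Let $\mathsf{D}_1=\partial_{y_1}+\ve\partial_s$ and $\mathsf{D}_2=\partial_{y_2}$, and define
\[
\mathsf{L}=e^{-2s}(\mathsf{D}_1^2+\mathsf{D}_2^2),\qquad[F,G]=e^{-2s}(\mathsf{D}_1F\,\mathsf{D}_2G-\mathsf{D}_2F\,\mathsf{D}_1G).
\]
The functions $\psi=r\ve\Theta$ and $u=\nabla^\perp(r^2\ve^2\Phi)$ solve \eqref{hor}, written in vorticity form, provided that
\begin{equation}\label{lift}
\Theta_t+[\Phi,\Theta]=\mu\mathsf{L}\Theta,\qquad
r^2\ve^2\big(\mathsf{L}\Phi_t+[\Phi,\mathsf{L}\Phi]\big)-\mathsf{L}^2\Phi=[\Theta,\mathsf{L}\Theta].
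\end{equation}
We solve \eqref{lift} by a formal series $\sum_j\ve^j(\Theta_j,\Phi_j)$, with $\Theta_j$ even and $\Phi_j$ odd in $y_2$. The initial value of $\Theta_j$ is the $j$-th Taylor coefficient of $\Theta^{\rm in}$ in $\ve$.

The pair $(\Theta_0,\Phi_0)$ is the solution of \eqref{cell} with $a=a(s)$, evaluated at the time $e^{-2s}t$. For $j\geqslant1$ we obtain a linear system in $y$, in which $s$ is a parameter:
\begin{align*}
e^{2s}\partial_t\Theta_j+\{\Phi_0,\Theta_j\}+\{\Phi_j,\Theta_0\}-\mu\Delta\Theta_j&=F_j,\\
-\Delta^2\Phi_j-\{\Theta_j,\Delta\Theta_0\}-\{\Theta_0,\Delta\Theta_j\}&=G_j .
\end{align*}
Here $F_j$ is even and $G_j$ is odd in $y_2$, and both are determined by the terms of lower order. Since $\Delta^2$ is invertible on odd functions, the second equation determines $\Phi_j$ from $\Theta_j$ and $G_j$. The first is then a linear parabolic equation with a nonlocal term of order zero. So all the $(\Theta_j,\Phi_j)$ exist on $[0,T]$, are smooth, and vanish for $s$ outside the support of $a$.

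We claim that $\Phi_j|_{t=0}=0$ for all $j$. On each surface $s-\ve y_1=\mathrm{const}$, the operators $\mathsf{L}$ and $[\cdot,\cdot]$ are the Laplacian and the Poisson bracket in the planar variable $\ve^{-1}e^{s+i\ve y_2}$. In this variable, every function $\mathsf{L}^l\Theta^{\rm in}$ is locally a sum of radial functions supported in the same disjoint discs. Hence $[\mathsf{L}^l\Theta^{\rm in},\mathsf{L}^{l'}\Theta^{\rm in}]=0$ for all $l,l'\geqslant0$. It follows that
\[
\Theta=\sum_l\frac{(\mu t\mathsf{L})^l}{l!}\Theta^{\rm in},\qquad\Phi=0
\]
solves \eqref{lift} as a formal power series in $t$ and $\ve$. The equations for $(\Theta_j,\Phi_j)$ determine all time derivatives at $t=0$ recursively, so such a formal solution is unique. This proves the claim.

Let $\bar\psi$, $\bar u$ and $\bar B=\nabla^\perp\bar\psi$ be obtained by truncating the series after $j=10$. They are compactly supported in the annulus, and $\bar u$, $\nabla\bar u$, $\bar B$, $\ve\nabla\bar B$ are bounded. We have $\bar u(0)=0$ and $\bar\psi(0)=\psi^D+O(\ve^{11})$ in $C^1$. The residual of the equation for $\psi$ is $O(\ve^{10})$ in $C^2$. The residual $\mathcal{R}$ of the vorticity equation is $O(\ve^8)$ in $C^1$.

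(3) \emph{The pressure.} Let $G=\bar u_t+\bar u\cdot\nabla\bar u-\Delta\bar u-\bar B\cdot\nabla\bar B$. Then $G=O(1/\ve)$ and $\operatorname{curl}G=\mathcal{R}$. The polar components of $G$ have period $2\pi\ve$ in $\theta$, and $G_\theta$ is odd in $\theta$. Write $\langle\cdot\rangle$ for the mean in $\theta$, and $\partial_\theta^{-1}$ for the primitive with mean zero. Put
\[
\bar p=-\rho\,\partial_\theta^{-1}G_\theta+\int_\rho^\infty\langle G_\rho\rangle\dd\rho' .
\]
Then $G+\nabla\bar p=-\rho\,(\partial_\theta^{-1}\mathcal{R})\,e_\rho$, which is $O(\ve^8)$ in $C^1$. The first term of $\bar p$ is bounded because the period is $2\pi\ve$. To bound the second, let $\mathsf{S}=\bar u\otimes\bar u-\bar B\otimes\bar B$. The radial component of $\bar u_t-\Delta\bar u$ has mean zero, so
\[
\langle G_\rho\rangle=\partial_\rho\langle\mathsf{S}_{\rho\rho}\rangle+\rho^{-1}\langle\mathsf{S}_{\rho\rho}-\mathsf{S}_{\theta\theta}\rangle .
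\]
Since $\mathsf{S}$ is bounded, $\bar p$ is bounded uniformly in $\ve$.

(4) \emph{Conclusion.} We add the approximate solutions on all the annuli and the function $\psi^P+\eta t\Delta\psi^P$, taken with zero velocity. This last function is static at each time, has a bounded pressure, and solves the heat equation up to $O(\eta^2)$ in $C^2$. The supports are disjoint, so there are no cross terms. Since $\eta=\mu r^2\ve^2$, Lemma \ref{stab} applies to the sum. Together with Poincar\'e's inequality and the conservation of the mean of $\psi$, it gives
\[
\psi=\psi^P+r\ve\,\Theta_0+O(\ve^2),\qquad|u|=r\ve e^{-s}|\nabla_y\Phi_0|+O(\ve^2)\qquad\text{in }L^\infty L^2 .
\]
In particular, $\|(u,\psi-\psi^P)\|_{L^\infty L^2}\to0$.

As $\ve\to0$, the integral over $E$ of a continuous function of $(s,y)$ tends to the integral of its mean in $y$. On $E$ we have $1\leqslant e^{-2s}\leqslant4$ and $|\exp(-\mu e^{-2s}t)-e^{-\mu t}|\leqslant Cd/r$. Lemma \ref{celllem} therefore yields \eqref{sw}. This completes the proof of Proposition \ref{switch}. \qed

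\end{document}
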